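\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\lap}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vones}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\Sh}{\widehat{S}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}
\title{Deterministic $O(\sqrt{\log n})$-Approximate Sparsest Cut\\ in $O(m^{1+\delta})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how well a graph can be partitioned by a fast algorithm that uses no randomness. For every fixed $\delta>0$ we give a deterministic $O(m^{1+\delta})$ time algorithm that approximates sparsest cut, conductance and (bicriteria) balanced cut within a factor $O(\sqrt{\log n})$. This matches Sherman's randomized algorithm \cite{She}, up to the dependence of the constant on $\delta$, and answers a question of Chuzhoy, Gao, Li, Nanongkai, Peng and Saranurak \cite{CGLNPS}.

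Our main tool is a deterministic substitute for the random start vector of the power method. It approximates the spectral gap of a regular graph within a constant factor in $O(m^{1+\delta})$ time, provided the gap is not polynomially small.

As an application, we deterministically decompose any graph into pieces of conductance $\phi$ in $O(m^{1+\delta})$ time, while cutting an $O(\phi\log^{3/2}n)$ fraction of the edge weight.
\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be an undirected graph with $n$ nodes, $m$ edges and positive node weights $\pi$, and let $w(\partial S)$ be the weight of the edges leaving $S\subseteq V$. The sparsest cut problem asks for a set attaining
\[
\Phi_\pi(G)=\min_{\emptyset\ne S\subsetneq V}\ \frac{w(\partial S)}{\min\{\pi(S),\pi(V\setminus S)\}}~.
\]
The choice $\pi=\vones$ gives uniform sparsest cut, and taking $\pi$ to be the degrees gives conductance. Cutting a graph repeatedly along sparse cuts decomposes it into expanders. Since the work of Spielman and Teng \cite{ST}, this has been the first step of many fast graph algorithms. For example, the $\widetilde O(n/\epsilon)$-size sketches of the Laplacian and its pseudoinverse due to Jambulapati and Sidford \cite{JS} are built on such a partition, and their size grows with the inverse square of its conductance.

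The problem is NP-hard, and the best known approximation ratio is the $O(\sqrt{\log n})$ of Arora, Rao and Vazirani \cite{ARV}. A long line of faster algorithms \cite{AHK,KRV,AK,OSVV} led to the result of Sherman \cite{She}, who obtained ratio $O(\sqrt{\log n/\delta})$ from about $n^\delta$ maximum flows. All of these faster algorithms are randomized. They sketch an implicitly given matrix by multiplying it with random vectors.

Deterministic partitioning underlies many deterministic algorithms for flows, Laplacian systems and dynamic graphs. The first almost linear time algorithm for it was given by Chuzhoy et al.\ \cite{CGLNPS}, with ratio $(\log n)^{O(1/\delta^2)}$ in $O(m^{1+\delta})$ time. Chuzhoy \cite{Chu} later reached a fixed, though large, power of $\log n$ in $m^{1+o(1)}$ time. The authors of \cite[Section 8]{CGLNPS} asked the natural remaining question: can a deterministic algorithm achieve ratio $O(\sqrt{\log n})$ in $O(m^{1+\delta})$ time?

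In this paper we show that it can. The first obstacle already appears when the input is a good $3$-regular expander, because the algorithm must then verify this fact while losing much less than a factor $\log n$. A randomized algorithm would estimate the second eigenvalue $\lambda_2$ of the Laplacian $\lap$ by the power method. In Section~\ref{sec:gap} we show how to do without the random start vector.

\begin{theorem}[Approximating the Spectral Gap]\label{thm:gap}
For every $\delta>0$ there are a constant $c>0$ and a deterministic algorithm with the following guarantee. Given a connected graph with weighted degrees at most $1$ and a number $\lambda\in[n^{-c},1]$, in $O(m^{1+\delta})$ time it either returns a nonzero $x\perp\vones$ with $x^\top\lap x\le\lambda\|x\|^2$, or correctly reports that $\lambda_2(\lap)\ge c\lambda$.
\end{theorem}

The deterministic algorithms mentioned above lose polylogarithmic factors on this task, even for constant $\lambda$. In Section~\ref{sec:cut} we combine a robust form of Theorem~\ref{thm:gap} with a new reduction to prove our main result.

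\begin{theorem}[Approximating Sparsest Cut]\label{thm:cut}
For every $\delta>0$ there is a deterministic algorithm that, given a connected graph with polynomially bounded positive integer edge and node weights, finds in $O(m^{1+\delta})$ time a cut of sparsity $O_\delta(\sqrt{\log n})\cdot\Phi_\pi(G)$.
\end{theorem}

To our knowledge, no deterministic algorithm with ratio $o(\log n)$ and subquadratic running time was known. In Section~\ref{sec:decomp} we derive the two forms of partitioning that applications use most.

\begin{theorem}[Expander Decompositions and Balanced Cuts]\label{thm:decomp}
For every $\delta>0$ and every graph as in Theorem~\ref{thm:cut}, each of the following can be computed deterministically in $O(m^{1+\delta})$ time.
\begin{enumerate}
\item Given $\phi\in(0,1)$, a partition of $V$ into sets inducing subgraphs of conductance at least $\phi$, such that the edges between sets have total weight $O_\delta(\phi\log^{3/2}n)\cdot\Vol(V)$.
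\item A cut with at least $\pi(V)/4$ on each side and weight $O_\delta(\sqrt{\log n})\cdot\mathrm{OPT}$. Here $\mathrm{OPT}$ is the least weight of a cut with at least $\pi(V)/3$ on each side, assuming one exists.
\end{enumerate}
\end{theorem}

In particular, the partition in \cite{JS} can be computed deterministically, with conductance $\Omega_\delta(\log^{-3/2}n)$ in place of $\Omega(\log^{-2}n)$. If $\delta$ tends to zero slowly, our algorithms run in $m^{1+o(1)}$ time, and the factors above become $(\log n)^{1/2+o(1)}$ and $(\log n)^{3/2+o(1)}$. We note two limitations. Our constant is $2^{2^{O(1/\delta)}}$, whereas Sherman's is $O(\delta^{-1/2})$. We also do not reach time $m\cdot\mathrm{polylog}(n)$, which applications such as \cite{MPY} would need.

Section~\ref{sec:prelim} fixes notation and states the results we import, and Section~\ref{sec:approach} compares our approach with earlier ones. Sections~\ref{sec:gap}, \ref{sec:cut} and \ref{sec:decomp} contain the proofs of the three theorems.

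\section{Preliminaries}\label{sec:prelim}

We write $w(S,T)$ for the weight of the edges between $S$ and $T$, $G[S]$ for an induced subgraph, and $\Vol(S)$ for the sum of the weighted degrees in $S$. A graph with one node has $\Phi_\pi=\infty$. The Laplacian satisfies $x^\top\lap x=\sum_{uv\in E}w_{uv}(x_u-x_v)^2$. We use $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_F$ for the Frobenius norm. The matrix $J$ is the orthogonal projection onto $\vones$, and $\log$ is in base $2$.

\begin{definition}[Bounded Matrix]
A real matrix is \emph{bounded} if it is symmetric and the absolute values in each row sum to at most $1$.
\end{definition}

A bounded matrix has norm at most $1$, and its square is bounded.

Throughout, $\delta\in(0,1/2]$ is fixed. Constant factors in running times, and those marked $O_\delta$, may depend on $\delta$. The constant in an exponent $O(\delta)$ is absolute, so our theorems follow by rescaling $\delta$. In every lemma the size parameter $N$ is assumed to exceed a threshold that depends only on the fixed parameters. As is usual for spectral algorithms, we count arithmetic operations at unit cost. All flow instances have integer capacities.

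\begin{lemma}[Maximum Flow \cite{vdB}]\label{lem:flow}
In a graph with $m$ edges and integer capacities at most $U$, an integral maximum flow and a minimum cut can be computed deterministically in $m^{1+o(1)}\log U$ time.
\end{lemma}

Dynamic trees \cite{SlT} decompose an integral flow of value $O(m)$ implicitly into unit paths in $O(m\log m)$ time. Within the same time they report the endpoints and the length of every path. Given a multiplier for each path, they also report the total load on every edge.

\begin{lemma}[Explicit Expanders \cite{GG,CGLNPS}]\label{lem:exp}
For every $k$, one can construct deterministically in $O(k)$ time a graph on $k$ nodes with degrees at most $9$ in which every set $S$ of at most $k/2$ nodes has $\Omega(|S|)$ outgoing edges.
\end{lemma}

By Cheeger's inequality these graphs have $\lambda_2(\lap)=\Omega(1)$.

Finally, we use standard facts about a uniform vector $g\in\{\pm1\}^k$. For $a\in\R^k$ we have $\E\langle g,a\rangle^2=\|a\|^2$ and $\E\langle g,a\rangle^4\le3\|a\|^4$, and hence $\E|\langle g,a\rangle|\ge\|a\|/\sqrt3$. These bounds need only $4$-wise independence, which is provided by an explicit sample space of size $O(k^2)$ \cite{ABI}. If $g^{(i)}$ denotes $g$ with coordinate $i$ flipped, the Poincar\'e inequality on the cube states that
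\begin{equation}\label{eq:poincare}
\operatorname{Var}f(g)\le\frac12\,\E\sum_i\big(f(g)-f(g^{(i)})\big)_+^2~.
\end{equation}

\section{Approach}\label{sec:approach}

We first recall where earlier algorithms need randomness or lose logarithms (Section~\ref{sub:prev}), and then outline how we avoid both (Section~\ref{sub:ours}).

\subsection{Previous Approaches}\label{sub:prev}

\textbf{Randomized Partitioning.} To certify that $G$ has no sparse cut, it suffices to route an expander in $G$ with low congestion. Routing a fixed expander can lose a factor $\log n$ \cite{LR}, while choosing the expander to suit $G$ loses only $O(\sqrt{\log n})$ \cite{ARV}. The algorithms of \cite{AK,She} build this expander by matrix multiplicative weights. They use random vectors twice: to sketch a matrix exponential, and to choose the directions along which flow is sent.

\textbf{Deterministic Partitioning.} The algorithm of \cite{CGLNPS} uses the cut-matching game of \cite{KKOV}, in which each move solves a balanced cut problem in the expander under construction. That problem is solved recursively, and logarithmic factors are lost at each level. The algorithms of \cite{Chu,CKPS} use shortest paths instead. All of these ultimately certify expansion by flows or distances, and they lose at least a logarithmic factor.

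\subsection{Our Approach}\label{sub:ours}

\textbf{Approximating the Spectral Gap.} Suppose we want to detect a large eigenvalue of a bounded $N\times N$ matrix. Write each index with a constant number of digits. We square the matrix, keep only the entries whose indices agree in one more digit, and renormalize. By Cauchy--Schwarz, a large quadratic form stays fairly large under this step. After constantly many steps the matrix is diagonal, and its large entries can be read off. This pairing by digits is modeled on the algorithm of Blum, Kalai and Wasserman for noisy parities \cite{BKW}.

As in \cite{RV,PS}, we must sparsify after each squaring. The deterministic sparsifier of Li and Vaughn \cite{LV} takes almost linear time only on dense inputs, so we prove the statement we need. We apply the same pairing to a matrix of undetermined signs, and then choose the signs to make the final diagonal small.

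We must also turn the large diagonal entries back into a vector for the original matrix. This vector has to be spread out, so that many small cuts can be removed at once. A direct argument loses a factor at every level, and these factors multiply to more than $N$. Lemma~\ref{lem:lift} pays such a factor only once for a long stretch of levels.

\textbf{Approximating Sparsest Cut.} A constant-factor eigenvector routine is too coarse to sketch a matrix exponential, so we do not use matrix multiplicative weights. We fix lengths on the edges of $G$ and collect a \emph{pool} of pairs joined by short walks. By reweighting the pool, in the spirit of \cite{AHK}, we find either an expander in it or $d\approx\delta\log N$ balanced cuts, few of which separate any given pool pair.

These cuts map the nodes into a cube with only $2^d\approx N^\delta$ points, so we can send flow along \emph{every} direction in $\{\pm1\}^d$. The chaining argument of \cite{ARV} then gives many new pairs that are far apart in the cube and are joined by about $\sqrt d$ flow paths. Such pairs are also far apart in the pool, so a girth argument limits how often this can happen. We therefore end with an expander routed along short walks. Ordinary multiplicative weights then converts short length into low congestion.

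\section{Approximating the Spectral Gap}\label{sec:gap}

Here we prove Theorem~\ref{thm:gap}. We sparsify bounded matrices in Section~\ref{sub:sparse}, construct the start vector in Section~\ref{sub:start}, and apply it to graphs in Section~\ref{sub:graphs}.

\subsection{Sparsifying Bounded Matrices}\label{sub:sparse}

Set $p=\lceil2/\delta\rceil$, $\rho=\delta/(10\cdot3^p)$ and $\xi=N^{-\rho}$. The goal of this subsection is the following.

\begin{lemma}[Sparsifying Bounded Matrices]\label{lem:sparse}
Given a bounded $M\in\R^{N\times N}$ with $m$ nonzero entries, we can compute deterministically in $O((m+N)N^\delta)$ time a bounded $M'$ with $\|M-M'\|\le\xi$. The support of $M'$ lies inside that of $M$, and $M'$ has at most $4N^\delta$ nonzero entries per row.
\end{lemma}

We begin with an application of the method of pessimistic estimators \cite{Rag}. For a set $\chi$ of variables, write $s^\chi=\prod_{x\in\chi}s_x$.

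\begin{lemma}[Signing Polynomials]\label{lem:poly}
Let $f_1,\dots,f_k$, with $k\le3N$, be polynomials in variables $s_x\in\{\pm1\}$, and let $\eta\le1/\log N$. Suppose that $f_i$ is a sum of at most $T_i$ terms $\pm s^\chi$ with $\chi\neq\emptyset$, and that each variable occurs in at most $\eta T_i$ of these terms. Then in time nearly linear in the input size we can find $s$ with $|f_i(s)|=O(T_i\sqrt{\eta\log N})$ for all $i$.
\end{lemma}

\begin{proof}
Order the variables and group the terms by their last variable. This gives $f_i/T_i=\sum_xs_xa_{ix}$, where $a_{ix}$ depends only on earlier variables, $|a_{ix}|\le\eta$ and $\sum_x|a_{ix}|\le1$. Let $\tau=\frac12\sqrt{\log N/\eta}$, so that $\tau|a_{ix}|\le\frac12$. Consider the potential
\[
\sum_i\Big(\prod_x(1+\tau s_xa_{ix})+\prod_x(1-\tau s_xa_{ix})\Big),
\]
with products over the variables fixed so far. Its current value is the average of its two possible next values. We can therefore fix the variables in order without increasing it. Fixing $s_x$ involves only the terms whose last variable is $x$.

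At the end every product is at most $2k\le6N$. Since $\ln(1+t)\ge t-t^2$ for $|t|\le\frac12$, we get $\tau|f_i(s)|/T_i\le\ln(6N)+\tau^2\eta$.
\end{proof}

\begin{lemma}[Signing Matrices]\label{lem:sign}
Let $u=\lfloor N^{\delta/(8\cdot3^p)}\rfloor$ and $\Delta\ge N^\delta$. Let $F\subseteq[N]^2$ have at most $\Delta$ positions in each row and column, and let $\sigma\in\{\pm1\}^F$. In $O((|F|+N)N^{\delta/3})$ time we can find $s\in\{\pm1\}^F$ such that the matrix with entries $s$ on $F$ and $0$ elsewhere has norm at most $\Delta/u$. Moreover, $|\sum_x\sigma_xs_x|\le\Delta/u$ along each row and each column.
\end{lemma}

\begin{proof}
Write the indices with $p$ digits in base $K=\lceil N^{1/p}\rceil$. Put
\[
r_j=u^{4\cdot3^j},\qquad R_j=r_0\cdots r_{j-1}=u^{2\cdot3^j-2},\qquad\Delta_j=\Delta R_j~.
\]
Then $R_p\le N^{\delta/4}$, and $Kr_j\le\Delta$ for $j<p$. A \emph{term} is a triple $(a,b,\chi)$ consisting of a row, a column and a set of variables. For $j=0,\dots,p$ we build a multiset $\mathcal T_j$ of at most $|F|R_j$ terms such that
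\begin{itemize}
\item each row and each column contains at most $\Delta_j$ terms,
\item in each term, $a$ and $b$ agree in their first $j$ digits and $|\chi|=2^j$, and
\item each variable occurs in at most $2^jR_j$ terms.
\end{itemize}
Let $A_j=\sum_{(a,b,\chi)\in\mathcal T_j}s^\chi e_ae_b^\top$. The multiset $\mathcal T_0$ has the term $(a,b,\{x\})$ for each $x=(a,b)\in F$, so $A_0$ is the matrix we want to bound.

Given $\mathcal T_j$, classify its terms by their column and by digit $j+1$ of their row. Split each class into groups of size $r_j$, with at most one smaller group. For each ordered pair $(a,b,\chi),(a',b,\chi')$ in a common group with $\chi\cap\chi'=\emptyset$, put $(a,a',\chi\cup\chi')$ into $\mathcal T_{j+1}$. A term is the first member of at most $r_j$ pairs and the second member of at most $r_j$ pairs. The three properties are therefore preserved.

Let $Z$ have one column $\sum s^\chi e_a$ for each group, summed over the terms of that group. Then $A_j=ZY$, where the $0/1$ matrix $Y$ maps each group to its column. A column has at most $\Delta_j/r_j+K\le2\Delta_j/r_j$ groups, so $\|Y\|^2\le2\Delta_j/r_j$. The symmetric matrix $ZZ^\top-A_{j+1}$ collects the pairs with $\chi\cap\chi'\ne\emptyset$. Each term shares a variable with at most $4^jR_j$ terms, so this matrix has absolute row sums at most $4^jR_j\Delta_j$. Writing $\nu_j=\|A_j\|/\Delta_j$, we obtain for every $s$ that
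\begin{equation}\label{eq:nu}
\nu_j^2\le2\nu_{j+1}+2\cdot4^jR_j/r_j=2\nu_{j+1}+2\cdot4^ju^{-2\cdot3^j-2}~.
\end{equation}

The matrix $A_p$ is diagonal. Apply Lemma~\ref{lem:poly} with $\eta=2^p/\Delta$ to its $N$ diagonal entries (with $T_i=\Delta_p$) and to the $2N$ row and column sums in the statement (with $T_i=\Delta$). The relative error is $O(\sqrt{\eta\log N})\le N^{-\delta/8}\le u^{-3^p}$. This bounds the sums and gives $\nu_p\le u^{-3^p}$. Since $u$ is large, downward induction with \eqref{eq:nu} gives $\nu_j\le u^{-3^j}$ for all $j$. In particular $\nu_0\le1/u$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
We round one bit at a time, as in \cite{LSV}. First round all entries toward zero to multiples of $2^{-b}$, where $b=\lceil2\log N\rceil$. This changes $M$ by at most $1/N$ in norm.

While $2^b\ge N^\delta$, let $F$ be the set of positions that hold odd multiples of $2^{-b}$, and let $\sigma$ be the signs of these entries. As long as all absolute row and column sums are at most $2$, Lemma~\ref{lem:sign} applies with $\Delta=2^{b+1}$. Add $2^{-b}s_x$ to each entry $x\in F$ and decrease $b$ by one. This changes the absolute value of entry $x$ by exactly $2^{-b}\sigma_xs_x$. So the step changes the matrix by at most $2/u$ in norm, and it changes each absolute row or column sum by at most $2/u$.

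Over all $O(\log N)$ steps these changes total $O(\log N/u)=o(\xi)$, so the sums do stay below $2$. At the end each row and column has at most $2N^\delta$ nonzero entries. Average the matrix with its transpose, and divide by $1+O(\log N/u)$ to make it bounded.
\end{proof}

\subsection{Finding a Start Vector}\label{sub:start}

The next theorem finds a set $X$ outside which the quadratic form is small. It also finds a start vector whose image has mass almost $|X|$.

\begin{theorem}[Start Vectors]\label{thm:start}
There is a constant $\kappa=\kappa(\delta)\in(0,\rho/2]$ with the following property. Given a bounded $M\in\R^{N\times N}$ with $O(N^\delta)$ nonzero entries per row, we can compute deterministically in $N^{1+O(\delta)}$ time a set $X\subseteq[N]$ and a vector $y\in[-1,1]^N$ such that
\begin{enumerate}
\item $x^\top Mx\le N^{-\kappa}\|x\|^2$ for every $x$ that vanishes on $X$, and
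\item $\|My\|^2\ge N^{-\rho}\max\{\|y\|^2,\,N^{-\delta}|X|\}$.
\end{enumerate}
\end{theorem}

In this subsection we set
\[
B=\lceil10/\delta\rceil,\qquad L=\lceil13B/\rho\rceil,\qquad K=\lceil N^{1/L}\rceil,\qquad\theta=K^{-6}~.
\]
Then $B\ge20$, $K\ge16B$ and $\xi\le K^{-12B}$. We write the indices with $L$ digits in base $K$.

We construct bounded matrices $M=M_0,M_1,\dots,M_L$, where $M_j$ is supported on pairs that agree in their first $j$ digits. Given $M_j$, let $\Pi_{j,i}$ be the projection onto the coordinates whose digit $j+1$ equals $i$. Let $W_{j,i}$ be the diagonal matrix whose entry $b$ is $1/K$ plus the absolute sum of row $b$ of $M_j\Pi_{j,i}$. Define
\[
T_{j,i}=W_{j,i}^{-1}M_j\Pi_{j,i}
\qquad\text{and}\qquad
\Mh_{j+1}=\sum_{i=1}^K\Pi_{j,i}M_jT_{j,i}=\sum_{i=1}^KT_{j,i}^\top W_{j,i}T_{j,i}~.
\]
Each $T_{j,i}$ has absolute row sums at most $1$. The first formula therefore shows that $\Mh_{j+1}$ has absolute row sums at most $1$, and that it is supported on pairs agreeing in their first $j+1$ digits. The second shows that it is symmetric and positive semidefinite. We obtain $M_{j+1}$ by applying Lemma~\ref{lem:sparse} to $\Mh_{j+1}$. The whole construction takes $N^{1+O(\delta)}$ time.

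We have $M_j=\sum_iW_{j,i}T_{j,i}$ and $\sum_iW_{j,i}\preceq2I$. Cauchy--Schwarz in each coordinate then gives the first inequality below, and $W_{j,i}\succeq I/K$ gives the second:
\begin{equation}\label{eq:two}
\|M_jx\|^2\le2\,x^\top\Mh_{j+1}x,
\qquad\qquad
\sum_i\|T_{j,i}x\|^2\le K\,x^\top\Mh_{j+1}x~.
\end{equation}

A \emph{witness of mass $z>0$ at level $k$} is a vector $y\in[-1,1]^N$ with $\|y\|^2=z$ and $y^\top M_ky\ge\theta z$.

\begin{lemma}[Lifting Witnesses]\label{lem:lift}
Given a witness of mass $z$ at level $k$, we can compute the following in $N^{1+O(\delta)}$ time.
\begin{enumerate}
\item If $k<4B$, a vector $y'\in[-1,1]^N$ with $\|y'\|^2\le z$ and $\|My'\|^2\ge N^{-\rho}z$.
\item If $k\ge4B$, a witness of mass at least $K^{-19}z$ at a level below $k-2B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y$ be the witness and let $s=\lfloor\theta z/(16B)\rfloor$. Start from the one-column matrices $U_k=V_k=y$. For $j=k-1,\dots,\max\{k-4B,0\}$ define
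\[
U_j=\big[\,\Pi_{j,1}U_{j+1}\mid\cdots\mid\Pi_{j,K}U_{j+1}\,\big],
\qquad
V_j'=\big[\,T_{j,1}V_{j+1}\mid\cdots\mid T_{j,K}V_{j+1}\,\big],
\]
and obtain $V_j$ from $V_j'$ by zeroing its $s$ rows of largest norm. These matrices have at most $K^{4B}$ columns, and $\|U_j\|_F^2=z$. Write $v_j=\|V_j\|_F^2$. By \eqref{eq:two},
\begin{equation}\label{eq:v}
v_j\le\|V_j'\|_F^2\le K\tr(V_{j+1}^\top\Mh_{j+1}V_{j+1})\le Kv_{j+1}~,
\end{equation}
and so $v_j\le K^{k-j}z$.

We claim that $\tr(U_j^\top M_jV_j)$ changes little from one level to the next. The definition of $\Mh_{j+1}$ gives
\[
\tr(U_j^\top M_jV_j')=\tr(U_{j+1}^\top\Mh_{j+1}V_{j+1})\ge\tr(U_{j+1}^\top M_{j+1}V_{j+1})-\xi K^{2B}z~.
\]
Also $U_jV_j'^\top=\sum_i\Pi_{j,i}U_{j+1}V_{j+1}^\top T_{j,i}^\top$. Each row of this matrix comes from a single $i$, and $T_{j,i}$ has absolute row sums at most $1$. By induction, all entries of $U_jV_j'^\top$ and $U_jV_j^\top$ lie in $[-1,1]$. Since $M_j$ is bounded, zeroing one row of $V_j'$ changes the trace by at most $1$. Each level thus loses at most $\xi K^{2B}z+s\le\theta z/(8B)$. For all $j$ in our range we conclude that
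\begin{equation}\label{eq:val}
\tr(U_j^\top M_jV_j)\ge\theta z/2,\qquad\text{and hence}\qquad v_j\ge\theta^2z/4\ge K^{-B}z~.
\end{equation}

Suppose $k<4B$. Then \eqref{eq:val} holds for $j=0$, and Cauchy--Schwarz gives $\|MU_0\|_F^2\ge\theta^2z^2/(4v_0)\ge K^{-5B}z$. So some column $y'$ of $U_0$ has $\|My'\|^2\ge K^{-9B}z\ge N^{-\rho}z$. This column is $y$ with some coordinates zeroed, which proves the first part.

Suppose $k\ge4B$. We have $v_{k-4B}/v_{k-2B}\ge K^{-3B}$, and this ratio is a product of $B$ ratios $v_{j-1}/v_{j+1}$. So some $j$ with $k-4B<j<k-2B$ has $v_{j-1}\ge K^{-3}v_{j+1}$. By \eqref{eq:v} and the zeroing step, every row of $V_j$ has squared norm at most $Kv_{j+1}/(s+1)$. Let $Y=V_j\sqrt{(s+1)/(Kv_{j+1})}$. Its rows have norm at most $1$, and \eqref{eq:v} at levels $j$ and $j-1$ gives
\[
\|Y\|_F^2\le s+1,\qquad\tr(Y^\top\Mh_jY)\ge K^{-5}(s+1)~.
\]

It remains to reduce $Y$ to one column. Let $g$ be a $4$-wise independent sign vector, let $x=Yg$, and let $\bar x$ be $x$ with its entries clipped to $[-K^3,K^3]$. Then $\E\|\bar x\|^2\le s+1$, and
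\[
\E\|x-\bar x\|^2\le K^{-6}\sum_a\E x_a^4\le3K^{-6}(s+1)~.
\]
Since $0\preceq\Mh_j\preceq I$, we have $\bar x^\top\Mh_j\bar x\ge\frac12x^\top\Mh_jx-\|x-\bar x\|^2$. Therefore
\[
\E\big[\bar x^\top M_j\bar x-\theta\|\bar x\|^2\big]\ge\big(\tfrac12K^{-5}-3K^{-6}-\xi-\theta\big)(s+1)\ge K^{-6}(s+1)~.
\]
Try all $O(K^{8B})$ choices of $g$ and take one that attains this bound. It satisfies $\|\bar x\|^2\ge\bar x^\top M_j\bar x\ge K^{-6}(s+1)$. So $\bar x/K^3$ is a witness at level $j$ of mass at least $K^{-12}(s+1)\ge K^{-19}z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:start}]
The matrix $M_L$ is diagonal. Let $X=\{a:M_L(a,a)\ge\theta\}$, and let $x$ be a unit vector that vanishes on $X$. Then $x^\top M_Lx\le\theta$, and \eqref{eq:two} gives $(x^\top M_jx)^2\le2(x^\top M_{j+1}x+\xi)$. By downward induction, $x^\top M_jx\le4\theta^{2^{j-L}}$. The case $j=0$ proves the first claim with $\kappa=1/(L2^L)$.

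If $X$ is empty, take $y=0$. Otherwise the indicator vector of $X$ is a witness of mass $|X|$ at level $L$. Apply the second part of Lemma~\ref{lem:lift} until the level is below $4B$, which takes at most $L/(2B)$ applications. Since $K^L\le2^LN$, the final mass is at least $K^{-19L/(2B)}|X|\ge N^{-\delta}|X|$. The first part of the lemma now gives $y$.
\end{proof}

\subsection{From Matrices to Graphs}\label{sub:graphs}

\begin{lemma}[Robust Spectral Gap]\label{lem:gap}
Let $c=\kappa/160$. Given a graph with $N$ nodes, $m$ edges and weighted degrees at most $1$, and given $\lambda\in[N^{-c},1]$, we can compute in $(m+N)N^{O(\delta)}$ time a set $X$ and a vector $x\in[-2,2]^N$ with $x\perp\vones$ such that
\begin{enumerate}
\item $v^\top\lap v\ge c\lambda\|v\|^2$ for every $v$ that vanishes on $X$ and has $\|(I-J)v\|^2\ge\|v\|^2/10$, and
\item $x^\top\lap x\le\lambda\|x\|^2$ and $\|x\|^2\ge N^{-2\delta}|X|$.
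\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $P=I-\lap/2$ is bounded and positive semidefinite. Let $t$ be a power of two between $4\ln N/\lambda$ and $8\ln N/\lambda$. Sparsify $P$ by Lemma~\ref{lem:sparse}, and then square and sparsify $\log t$ times. A squaring at most doubles the error, so the result is within $2t\xi$ of $P^t$. Applying the same procedure to the expander of Lemma~\ref{lem:exp}, scaled by $1/9$ and with exponent $O(\log N)$, approximates $J$ within $O(\xi\log N)$. Half the difference of the two results is a bounded matrix $M$ with $O(N^\delta)$ nonzero entries per row and
\[
\|2M-(P^t-J)\|\le N^{-\rho/2}~.
\]
Obtain $X$ and $y$ from Theorem~\ref{thm:start}, and compute $x=(P^t-J)y$ with $t$ multiplications by $P$. Then $x\perp\vones$ and $x\in[-2,2]^N$.

For the first claim, let $v\neq0$, $v'=(I-J)v$ and $R=v^\top\lap v/\|v'\|^2$. Jensen's inequality gives
\[
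(1-R/2)^t\le\frac{v^\top(P^t-J)v}{\|v'\|^2}\le10\,(2N^{-\kappa}+N^{-\rho/2})\le N^{-\kappa/2}~.
\]
Since $1-R/2\ge e^{-R}$ for $R\in[0,1]$, it follows that $R\ge\kappa\lambda/16$, as required.

For the second claim, $\|x\|\ge2\|My\|-N^{-\rho/2}\|y\|\ge\|My\|$. Thus $\|x\|^2\ge N^{-2\delta}|X|$ and $\|y\|^2\le N^\rho\|x\|^2$. Splitting the spectrum of $\lap$ at $\lambda/2$ gives
\[
x^\top\lap x\le\tfrac\lambda2\|x\|^2+2e^{-t\lambda/2}\|y\|^2\le\big(\tfrac\lambda2+2N^{\rho-2}\big)\|x\|^2\le\lambda\|x\|^2~.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Graphs of constant size are handled directly. Otherwise apply Lemma~\ref{lem:gap}. If $X$ is empty, then $\lambda_2(\lap)\ge c\lambda$. If not, then $x\ne0$ and we return it.
\end{proof}

\section{Approximating Sparsest Cut}\label{sec:cut}

In this section we prove Theorem~\ref{thm:cut} through a stronger statement, which we use again in Section~\ref{sec:decomp}. Fix the absolute constants
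\[
\beta=1/100,\qquad\gamma=\beta^2/64,\qquad\zeta=\beta\gamma/80~.
\]

\begin{theorem}[Cut or Prune]\label{thm:prune}
Let $G$ have positive integer edge and node weights at most $U$, and let $\phi\in[1/U,U]$ be a power of two, where $U\geq 2$. In $O((m+n)^{1+\delta}\log U)$ time we can deterministically compute a possibly empty set $X$ with
\[
\pi(X)\le\pi(V)/2\qquad\text{and}\qquad w(\partial X)\le O_\delta(\sqrt{\log n})\cdot\phi\,\pi(X)~.
\]
The algorithm also correctly reports either that $\pi(X)\ge\gamma\pi(V)/4$ or that $\Phi_\pi(G[V\setminus X])\ge\phi$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Run Theorem~\ref{thm:prune} for all $O(\log n)$ relevant powers of two, and return the sparsest nonempty $X$. For the value with $\Phi_\pi(G)<\phi\le2\Phi_\pi(G)$, neither report is possible when $X=\emptyset$. That run therefore finds a cut of the required sparsity.
\end{proof}

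Section~\ref{sub:const} partitions auxiliary graphs with constant loss, and Section~\ref{sub:comb} gives two combinatorial lemmas. Section~\ref{sub:route} uses these to route an expander, and Section~\ref{sub:trim} completes the proof of Theorem~\ref{thm:prune}.

\subsection{Partitioning with Constant Loss}\label{sub:const}

\begin{lemma}[Cut or Certify]\label{lem:oracle}
For every fixed $\epsilon>0$ there is an integer $C=C(\epsilon,\delta)$ with the following property. Given a graph $H$ on $[N]$ with $m$ edges of total weight at most $N$, in $(m+N)N^{O(\delta)}$ time we can find either
\begin{enumerate}
\item a set $S$ with $\beta N\le|S|\le(1-\beta)N$ and $w_H(\partial S)\le\epsilon N$, or
\item a vector $\mu\in\mathbb Z_{\ge0}^N$ with sum at most $N/40$ such that $Cw_H(\partial S)+\mu(S)\ge|S|$ whenever $|S|\le2N/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first reduce the degrees. Split the edges into parallel edges of weight at most $1$, which adds at most $N$ edges. Replace each node $v$ by $1+\lfloor\deg(v)/400\rfloor$ copies, and attach each of its edges in turn to its least loaded copy. Join the copies of $v$ by the expander of Lemma~\ref{lem:exp}. After dividing all weights by $410$, we have a graph $H'$ with weights $w'$, degrees at most $1$, and at most $N+N/200$ nodes.

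Let $\lambda$ be a small constant depending on $\epsilon$. We maintain a set $R$ of removed copies, initially empty, with complement $A$. While $|R|<N/50$, we apply Lemma~\ref{lem:gap} to $H'[A]$, and we stop if $|X|\le N^{1-\delta}$.

If $|X|>N^{1-\delta}$, subtract from $x$ its median. Let $f\ge0$ be whichever of the positive and negative parts of the result has larger norm. Then $f\le4$, and $f$ is supported on at most half of $A$. Also $\|f\|^2\ge\|x\|^2/2$ and $f^\top\lap f\le2\lambda\|f\|^2$. By Cauchy--Schwarz, $\sum w'_{ab}|f_a^2-f_b^2|\le2\sqrt\lambda\|f\|^2$, summed over the edges of $H'[A]$. For $\tau$ uniform in $[0,16]$ and $S_\tau=\{a:f_a^2>\tau\}$, this gives
\[
\E\big[4\sqrt\lambda\,|S_\tau|-w'(S_\tau,A\setminus S_\tau)\big]\ge\sqrt\lambda\,\|f\|^2/8~.
\]
So a sweep finds a set with $w'(S_\tau,A\setminus S_\tau)\le4\sqrt\lambda|S_\tau|$ and $|S_\tau|\ge\|f\|^2/32=\Omega(N^{1-3\delta})$. We move it to $R$. There are thus $O(N^{3\delta})$ iterations.

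Suppose the loop ends with $|R|\ge N/50$. Then $|R|\le0.53N$ and $w'(\partial R)\le4\sqrt\lambda N$. Move all copies of each node to the side that holds their majority. By Lemma~\ref{lem:exp} this moves $O(\sqrt\lambda N)$ copies, and each move adds at most $1$ to the cut. The corresponding set $S\subseteq[N]$ has $w_H(\partial S)=O(\sqrt\lambda N)$, and its size differs from $|R|$ by at most $N/200+O(\sqrt\lambda N)$. For small $\lambda$ this is the first outcome.

Suppose instead that we stop with $|X|\le N^{1-\delta}$. Let $|S|\le2N/3$, let $S'$ be the set of copies of nodes in $S$, and let $Z=S'\setminus(R\cup X)$. Then $|Z|\le0.7|A|$, so Lemma~\ref{lem:gap} applies to the indicator vector of $Z$ and gives
\[
c\lambda|Z|\le w'(Z,A\setminus Z)\le w_H(\partial S)+|S'\cap X|~.
\]
With $C=\lceil1/(c\lambda)\rceil$ we get $|S|\le|S'|\le Cw_H(\partial S)+(C+1)|S'\cap X|+|S'\cap R|$. Let $\mu(v)$ count the copies of $v$ in $R$ once and those in $X$ with multiplicity $C+1$. Its sum is at most $N/50+(C+1)N^{1-\delta}\le N/40$.
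\end{proof}

\subsection{Far Pairs and Short Cycles}\label{sub:comb}

Assume from now on that $\gamma N$ is an integer. Suppose each $v\in[N]$ has a \emph{label} $y_v\in\{\pm1/\sqrt d\}^d$, and that in every coordinate each sign occurs at least $\beta N$ times. Call $u$ and $v$ \emph{far} if $\|y_u-y_v\|>\zeta$. Equivalently, their labels differ in more than $\zeta^2d/4$ coordinates.

For $g\in\{\pm1\}^d$, let $A_g$ and $B_g$ be disjoint sets consisting of the $\gamma N$ elements with the smallest and the largest $\langle g,y_v\rangle$, respectively. Break ties so that $A_{-g}=B_g$.

The next lemma adapts the chaining argument of \cite{ARV,Lee,NRS} to the cube. The proof by variances follows the presentation in \cite{BS}.

\begin{lemma}[Chaining]\label{lem:chain}
For each $g\in\{\pm1\}^d$, let $\mathcal M_g\subseteq A_g\times B_g$ be a matching of size at least $\gamma N/8$, where $\mathcal M_{-g}$ is the reverse of $\mathcal M_g$. Then the union of these matchings contains a path with at most $h=\lceil\sqrt d\,\rceil$ edges whose endpoints are far.
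\end{lemma}

\begin{proof}
Let $\sigma_g=\min_{v\in B_g}\langle g,y_v\rangle-\max_{v\in A_g}\langle g,y_v\rangle\ge0$. We first show that $\E\sigma_g\ge\beta/2$. Choose $g,u,v$ uniformly and independently, and let $D=|\langle g,y_u-y_v\rangle|$. If the two labels differ in a fraction $t$ of the coordinates, then $\E_gD\ge2\sqrt{t/3}\ge t$. Hence $\E D\ge2\beta(1-\beta)\ge\beta$. On the other hand, $D\le\sigma_g$ unless $u$ or $v$ lies in $A_g\cup B_g$, and this has probability at most $4\gamma$. Since $\E D^2\le4$, Cauchy--Schwarz gives $\beta\le\E\sigma_g+4\sqrt\gamma=\E\sigma_g+\beta/2$.

Suppose that there is no path as claimed. For $k\le h$, let $f_k(v,g)$ be the maximum of $\langle g,y_u-y_v\rangle$ over all $u$ within $k$ edges of $v$, and let $F_k(v)=\E_gf_k(v,g)$. Every vector $y_u-y_v$ in this maximum has norm at most $\zeta$, so $F_k(v)\le\zeta\sqrt d$. If $a$ is the maximizing vector for $g$, then flipping $g_i$ lowers the maximum by at most $2|a_i|$. By \eqref{eq:poincare}, the variance of $f_k(v,g)$ is at most $2\zeta^2$. Thus $\E_g|f_k(v,g)-F_k(v)|\le1.5\zeta$.

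For $(v,v')\in\mathcal M_g$ and $k<h$ we have
\[
f_{k+1}(v,g)-f_k(v',g)\ge\sigma_g~.
\]
Let $q_v$ be the probability that $v$ is the first member of a pair in $\mathcal M_g$. By the symmetry between $g$ and $-g$, this is also the probability that $v$ is a second member. Sum the last inequality over $\mathcal M_g$, average over $g$, and replace each $f$ by its mean. We obtain
\[
\sum_vq_v\big(F_{k+1}(v)-F_k(v)\big)\ge\frac{\gamma N}{8}\cdot\frac\beta2-3\zeta N=2\zeta N~.
\]
Since $F_0=0$, summing over $k<h$ gives $2\zeta hN\le\sum_vq_vF_h(v)\le\zeta\sqrt d\,N$, a contradiction.
\end{proof}

The second lemma is the size bound for parallel greedy spanners \cite{HHT,BHHT}. We include the counting proof of \cite{BHHT}.

\begin{lemma}[Parallel Greedy Graphs]\label{lem:girth}
Let $q\ge2$ be an integer. Suppose the edge set $F$ of a graph on $[N]$ is partitioned into a sequence of matchings. Suppose also that the endpoints of no edge are joined by a walk of at most $2q$ edges from earlier matchings. Then $|F|\le qN^{1+1/q}$.
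\end{lemma}

\begin{proof}
Call a walk \emph{increasing} if it has $q$ edges, each from a later matching than the one before. Suppose two distinct increasing walks have the same start and the same end, and remove their common suffix. Their last edges are now distinct and share a node, so one of them is later than every other edge of both walks. The other edges join its endpoints, which is forbidden. There are therefore at most $N^2$ increasing walks.

Now place a hiker on each node and process the matchings in order, letting the hikers on each edge swap places. The hikers take $2|F|$ steps in total, so an increasing walk exists if $|F|\ge qN/2$. Deleting one edge per walk shows that there are at least $|F|-qN/2$ increasing walks, and the same holds for every subgraph. If $|F|>qN$, keep each edge independently with probability $t=qN/|F|$. Taking expectations gives $t^qN^2\ge qN/2\ge N$, which is the claim.
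\end{proof}

\subsection{Routing an Expander}\label{sub:route}

In this subsection $G$ has at most $N$ nodes and at most $N$ edges, with integer capacities $1\le c_e\le N$. There are $N$ \emph{tokens} placed on its nodes, and $\Sh$ denotes the set of tokens on $S\subseteq V$. A \emph{good cut} is a set $S$ with $c(\partial S)<\gamma N/2$ and at least $\gamma N/2$ tokens on each side. Our goal is the following.

\begin{lemma}[Good Cut or Certificate]\label{lem:tokens}
There is an integer $\alpha=O_\delta(\sqrt{\log N})$ such that in $N^{1+O(\delta)}$ time we can find either a good cut, or a vector $\mu\ge0$ on the tokens with sum at most $N/40$ and
\[
\alpha\,c(\partial S)+\mu(\Sh)\ge|\Sh|\qquad\text{whenever }|\Sh|\le2N/3~.
\]
\end{lemma}

We use the parameters
\[
d=\lceil\delta\log N\rceil,\quad h=\lceil\sqrt d\,\rceil,\quad q=\lceil1/\delta\rceil,\quad\Lambda=2^{\lceil24q/(\zeta^2\delta)\rceil},\quad Q=16d(h+1)/\gamma~.
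\]
Note that $\Lambda$ is a constant. Let $C=C(1/\Lambda,\delta)$ be as in Lemma~\ref{lem:oracle}. For edge lengths $\ell>0$, write $\ell(G)=\sum_ec_e\ell_e$. Algorithm~\ref{alg:short} handles one length function. It maintains a graph $H$ on the tokens, called the pool, and stores with each edge of $H$ an implicit walk in $G$ between its two tokens.

\begin{algorithm}[ht]
\caption{$\texttt{ShortFlow}(G,\ell)$}\label{alg:short}
\KwIn{A graph $G$ with capacities and tokens; edge lengths $\ell$}
\KwOut{A good cut, or edge loads $f$ and a vector $\mu$}
$H\gets$ the empty graph on the tokens\;
\For{\upshape round $1,2,\dots$}{
 Give every edge of $H$ weight $1/N$\;
 \For{$i=1,\dots,d$}{
  Apply Lemma~\ref{lem:oracle} to $H$ with $\epsilon=1/\Lambda$\;
  \If{\upshape it returns $\mu$}{
   Route the weight of each edge of $H$ along its walk\;
   \Return{\upshape the resulting loads $f$, and $\mu$}\;}
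  Let $S$ be the returned set; make coordinate $i$ of $y_v$ positive exactly for $v\in S$\;
  Multiply the weights of the edges leaving $S$ by $\Lambda$, then halve all weights\;
  Delete from $H$ all edges of weight more than $Q$\;
 }
 \For{\upshape each pair $\{g,-g\}\subseteq\{\pm1\}^d$}{
  Compute a maximum flow in $G$ from $A_g$ to $B_g$, with at most one unit per token\;
  \lIf{\upshape its value is less than $\gamma N/2$}{\Return{\upshape a minimum cut}}
  $\mathcal M_g\gets$ the token pairs joined by unit paths of length at most $4\ell(G)/(\gamma N)$\;
  $\mathcal M_{-g}\gets$ the reverse of $\mathcal M_g$\;
 }
 Mark all tokens unused\;
 \While{\upshape $\bigcup_g\mathcal M_g$ has a walk on unused tokens with at most $h$ edges and far endpoints}{
  Mark its tokens used, and shorten it to a path\;
  Add an edge to $H$ between its endpoints, storing the concatenated unit paths\;
 }
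}
\end{algorithm}

\begin{lemma}[Short Flows]\label{lem:short}
Algorithm~\ref{alg:short} runs in $N^{1+O(\delta)}$ time. It returns either a good cut, or loads $f\ge0$ and an integer vector $\mu\ge0$ with sum at most $N/40$ such that
\begin{enumerate}
\item $Cf(\partial S)+\mu(\Sh)\ge|\Sh|$ whenever $|\Sh|\le2N/3$,
\item $\sum_e\ell_ef_e\le(4h/\gamma)\,\ell(G)$, and
\item $f_e\le N^{3\delta}c_e$ for every edge $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first examine the reweighting. The total weight of $H$ is at most $N$ at the start of a round. A step adds at most $\Lambda\epsilon N=N$ and then halves the total, so it stays at most $N$. Hence Lemma~\ref{lem:oracle} always applies, and a round deletes at most $dN/Q=\gamma N/(16(h+1))$ edges. A surviving edge that is cut $k$ times has weight $\Lambda^k2^{-d}/N\le N$. Therefore
\[
k\le\frac{2\log N+d}{\log\Lambda}\le\frac{3d}{\delta\log\Lambda}\le\frac{\zeta^2d}{8q}~.
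\]
It follows that no far pair is joined by a walk of at most $2q$ surviving edges. The edges added in a round form a matching of far pairs. By Lemma~\ref{lem:girth}, the pool never has more than $qN^{1+\delta}$ edges.

Next we count the added edges. If a flow has value less than $\gamma N/2$, its minimum cut has capacity less than $\gamma N/2$ in $G$. This cut also leaves more than half of $A_g$ on the source side and more than half of $B_g$ on the sink side, so it is good. Otherwise, the unit paths have total length at most $\ell(G)$, and Markov's inequality gives $|\mathcal M_g|\ge\gamma N/4$. While at most $\gamma N/8$ tokens are used, each $\mathcal M_g$ has at least $\gamma N/8$ pairs of unused tokens, and Lemma~\ref{lem:chain} supplies another walk. A completed round thus adds at least $\gamma N/(8(h+1))$ edges, which is at least twice the number it deletes. Consequently there are $O(hqN^\delta)$ rounds.

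Now suppose that $f$ and $\mu$ are returned. The walk of any pool edge leaving $\Sh$ crosses $\partial S$, so $w_H(\partial\Sh)\le f(\partial S)$. This gives the first claim. Every stored walk has length at most $4h\ell(G)/(\gamma N)$, and the weights sum to at most $N$, which gives the second. The walks added in one round use each unit path at most once, and these paths come from fewer than $2^d$ feasible flows. All weights are at most $Q$, so $f_e/c_e=O(Q\cdot2^d\cdot hqN^\delta)\le N^{3\delta}$.

Finally we bound the time. A round makes $d$ calls to Lemma~\ref{lem:oracle} and fewer than $2^d$ calls to Lemma~\ref{lem:flow}. The paths and loads are handled by dynamic trees. For the while loop, we treat the $2^d$ labels one at a time. From the unused tokens with the current label we run depth-first search on the states (unused token, number of steps), looking for a token far from that label. Tokens never become unused during the loop, so a state from which the search has failed need not be explored again for this label. The loop therefore takes $O(h4^dN)$ time.
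\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tokens}]
We use multiplicative weights \cite{PST}. Let $W=N^{3\delta}$ and $a=4h/\gamma$, and start from $\ell_e=1/c_e$. Run Algorithm~\ref{alg:short} $T=\lceil W\log N/a\rceil$ times, stopping if it finds a good cut. After each run, multiply $\ell_e$ by $1+f_e/(Wc_e)$. This multiplies $\ell(G)$ by at most $1+a/W$.

Let $\bar f$ and $\bar\mu$ be the averages of the outputs. Since $1+t\ge2^t$ on $[0,1]$, at the end we have
\[
2^{T\bar f_e/(Wc_e)}\le c_e\ell_e\le\ell(G)\le N\exp(Ta/W)~.
\]
Thus $\bar f_e\le3ac_e$. Averaging the first claim of Lemma~\ref{lem:short} proves the lemma with $\mu=\bar\mu$ and $\alpha=3aC$.
\end{proof}

\subsection{Pruning General Graphs}\label{sub:trim}

It remains to remove the term $\mu$ from the certificate. We do this by a minimum cut computation, as in the trimming step of Saranurak and Wang \cite{SW}.

\begin{lemma}[Trimming]\label{lem:trim}
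Let $r>0$ and $\mu\in\R^V_{\ge0}$. Suppose that $r\,w(\partial S)+\mu(S)\ge\pi(S)$ whenever $\pi(S)\le\pi(V)/2$. Then one minimum cut computation yields a set $X$ with
\[
\pi(X)\le2\mu(V),\qquad r\,w(\partial X)\le\mu(X),\qquad\Phi_\pi(G[V\setminus X])\ge1/(4r)~.
\]
\end{lemma}

\begin{proof}
Let $X$ minimize $r\,w(\partial X)+\pi(X)/2-\mu(X)$. This is a minimum cut problem: connect a source to each $v$ with capacity $\mu(v)$, and connect each $v$ to a sink with capacity $\pi(v)/2$. Comparing $X$ with the empty set gives the first two claims.

Let $A=V\setminus X$, and let $S\subseteq A$ have $\pi(S)\le\pi(A)/2$. Comparing $X$ with $X\cup S$ gives the first inequality below, and the hypothesis gives the second:
\begin{align*}
r\,w(S,A\setminus S)-r\,w(S,X)-\mu(S)&\ge-\pi(S)/2,\\
r\,w(S,A\setminus S)+r\,w(S,X)+\mu(S)&\ge\pi(S)~.
\end{align*}
Their sum is the third claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prune}]
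Choose a sufficiently large multiple $N=O_\delta(m+n)$ of $1/\gamma$ with $m+n\le\gamma N/4$. Place $N$ tokens so that the number on $v$ is $N\pi(v)/\pi(V)$, rounded up or down. Let $\alpha$ be as in Lemma~\ref{lem:tokens}, and let $\psi=32\alpha\phi$. Apply that lemma with the capacities
\[
c_e=\min\Big\{N,\ \Big\lfloor\frac{Nw_e}{\psi\,\pi(V)}\Big\rfloor\Big\}~,
\]
omitting the edges of capacity zero.

Suppose it returns a good cut $S$. No edge of this cut has capacity $N$, so
\[
w(\partial S)\le\frac{\psi\,\pi(V)}{N}\big(c(\partial S)+m\big)\le\psi\,\pi(V)~.
\]
Each side has node weight at least $(\gamma N/2-n)\pi(V)/N\ge\gamma\pi(V)/4$. We return the lighter side.

Otherwise it returns a vector $\mu$. If $\pi(S)\le\pi(V)/2$, then $|\Sh|\le N/2+n\le2N/3$, and so
\[
\pi(S)\le\frac{\pi(V)}N\big(|\Sh|+|S|\big)\le\frac{w(\partial S)}{32\phi}+\frac{\pi(V)}N\big(\mu(\Sh)+|S|\big)~.
\]
The last term is additive in $S$ and totals at most $\pi(V)/10$. By Lemma~\ref{lem:trim} we obtain a set $X_1$ with $\pi(X_1)\le\pi(V)/5$ whose complement $A$ has $\Phi_\pi(G[A])\ge8\phi$.

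The cut around $X_1$ need not be sparse, so we trim a second time. If $\pi(S)\le\pi(V)/2$, then $\pi(A\setminus S)\ge0.3\,\pi(V)\ge\pi(S\cap A)/2$. Hence $w(\partial S)\ge4\phi\,\pi(S\cap A)$. Thus Lemma~\ref{lem:trim} applies to $G$ with $r=1/(4\phi)$, and with $\mu$ equal to $\pi$ on $X_1$ and zero elsewhere. It gives a set $X$ with
\[
\pi(X)\le2\pi(V)/5,\qquad w(\partial X)\le4\phi\,\pi(X),\qquad\Phi_\pi(G[V\setminus X])\ge\phi~.
\]

The vector from Lemma~\ref{lem:tokens} is an average of polynomially many integer vectors. Both trimming instances therefore scale to integer capacities at most $(NU)^{O(1)}$, and the running time follows from Lemma~\ref{lem:flow}.
\end{proof}

\section{Expander Decompositions and Balanced Cuts}\label{sec:decomp}

Both parts of Theorem~\ref{thm:decomp} follow by applying Theorem~\ref{thm:prune} repeatedly to induced subgraphs. Write $\alpha'=O_\delta(\sqrt{\log n})$ for the factor in that theorem.

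\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
For the first part, we may assume that $\phi\ge1/\Vol(V)$, since otherwise $G$ itself has conductance at least $\phi$. Round $\phi$ up to a power of two. Let $\pi$ be the degrees in $G$, and keep these node weights throughout. Apply Theorem~\ref{thm:prune}. If it certifies the complement of $X$, output that set and recurse on $X$, if $X$ is nonempty. Otherwise recurse on both sides.

Every output set has conductance at least $\phi$, even with respect to the original degrees. Each recursive call reduces the node weight by a factor $1-\gamma/4$ or better, so the depth is $O(\log n)$. The calls at one depth are on disjoint subgraphs, which bounds the running time. To bound the cut weight, charge $\alpha'\phi\,\pi(v)$ to each $v\in X$ in each call. Since $X$ has at most half of the current node weight, a node is charged $O(\log n)$ times. The total is $O(\alpha'\phi\log n)\cdot\Vol(V)$.

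For the second part, let $\phi$ be a power of two between $12\,\mathrm{OPT}/\pi(V)$ and $24\,\mathrm{OPT}/\pi(V)$. Start from $A=V$. While $\pi(A)>3\pi(V)/4$, apply Theorem~\ref{thm:prune} to $G[A]$ and remove $X$ from $A$.

Whenever $\pi(A)>3\pi(V)/4$, the optimal cut leaves more than $\pi(V)/12$ of $A$ on each side, so $\Phi_\pi(G[A])<\phi$. Every call except possibly the last thus removes at least a $\gamma/4$ fraction of $\pi(A)$, and there are $O(1)$ calls. At the end,
\[
\tfrac38\pi(V)\le\pi(A)\le\tfrac34\pi(V)\qquad\text{and}\qquad w(\partial A)\le\alpha'\phi\,\pi(V)\le24\alpha'\cdot\mathrm{OPT}~.
\]
Since $\mathrm{OPT}$ is unknown, we try all $O(\log n)$ relevant values of $\phi$, abandon any run that exceeds the bound on the number of calls, and return the lightest cut found.
\end{proof}

\end{document}
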